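\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\aXD}{a_{(X,\Delta)}}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Spec}{Spec}
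\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\dv}{div}

\title[A Noether bound for K-semistable singularities]{A Noether bound for K-semistable singularities via normalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a K-semistable log Fano cone of dimension $n$ and normalized volume $\theta n^n$, graded so that the polarization has log discrepancy $n$. We prove that the functions of degree at most $1/\theta$ map $X$ finitely and birationally onto its image. This bound does not involve the dimension, and it is optimal for every $n$. We also show that the coordinate ring is generated in degrees less than $n/\theta$. This makes the boundedness of K-semistable singularities effective in all dimensions. As an application, we extend the ordinary double point volume gap to klt pairs.
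\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every klt singularity degenerates to a K-semistable log Fano cone with the same normalized volume \cite{XZ25}. Liu, Moraga and S\"u{\ss} \cite[Theorem 1]{LMS} proved that in dimension three these cones are log bounded, once the normalized volume is bounded from below and the coefficients lie in a finite set. Zhuang \cite{Zhu23} obtained the same result independently. Xu and Zhuang \cite{XZ24} then proved it in every dimension; see \cite{HLQ24} for varying coefficients. These arguments rely on Birkar's boundedness theorems and give no explicit description of the bounding family.

In this article we find the optimal degree in which a K-semistable singularity is determined by its functions. The \emph{volume density} of an $n$-dimensional klt singularity is
\[
\theta=\theta(X,\Delta;x):=\nvol(X,\Delta;x)/n^n .
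\]
If $X=\Spec R$ is K-semistable, we scale its polarization to have log discrepancy $n$. This gives a grading $R=\bigoplus_{\lambda\geq 0}R_\lambda$ by real numbers. We write $R_{\leq\lambda}$ for the space of functions of degree at most $\lambda$, and $\CC[R_{\leq\lambda}]$ for the subalgebra it generates.

\begin{introthm}\label{thm:noether}
Let $(X,\Delta;x)$ be a K-semistable singularity of dimension $n\geq 2$ and volume density $\theta$. Then $R$ is the normalization of $\CC[R_{\leq 1/\theta}]$.

More precisely, let $\sigma$ be the least number such that $R$ is finite over $\CC[R_{\leq\sigma}]$. Then $1\leq\sigma\leq 1/\theta$, and $R$ is the normalization of $\CC[R_{\leq\beta}]$, where
\[
\beta:=\sigma\Big(1+(n-1)\big(1-(\theta\sigma)^{\frac1{n-1}}\big)\Big)
\;\leq\;\sigma\Big(1+\log\frac1{\theta\sigma}\Big)\;\leq\;\frac1\theta .
\]
\end{introthm}

The bound $1/\theta$ is attained in every dimension and for every rational $\theta\in(0,1]$; see Example~\ref{ex:sharp}. For a finite quotient $\bA^n/G$ the grading is the usual one and $1/\theta=|G|$, which is Noether's bound for the degrees of generating invariants \cite{Noe15}. The logarithmic expression has the shape of the bound for the Davenport constant of an abelian group in \cite{EK69}.

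Combining Theorem~\ref{thm:noether} with Skoda's theorem, we obtain an effective form of the boundedness theorems above.

\begin{introthm}\label{thm:bounded}
In the situation of Theorem~\ref{thm:noether}, the algebra $R$ is generated in degrees at most
\[
\max\{\theta^{-1},\,n(\theta^{-1}-1)\}.
\]
Embed $X\subset\bA^N$ by a minimal set of homogeneous generators, and take closures in $\PP^N$. Then
\[
\deg\overline X\leq n^n\theta^{1-n},\qquad N<n+n^n\theta^{1-n},\qquad
\deg\overline\Delta\leq n^{n+1}\theta^{-n}.
\]
In particular, for $\epsilon,\eta>0$, the $n$-dimensional K-semistable singularities with $\nvol>\epsilon$ and nonzero coefficients greater than $\eta$ are log bounded.
\end{introthm}

The full analogue of Noether's theorem would be the equality $R=\CC[R_{\leq1/\theta}]$. We do not prove this in general: Theorem~\ref{thm:noether} gives it up to normalization, and Theorem~\ref{thm:bounded} gives it up to a factor $n$ in the degree. It does hold for hypersurfaces (Corollary~\ref{cor:hyper}), which gives the optimal bound for the weights in \cite[Theorem 6]{LMS}. For arbitrary klt singularities we deduce $\nvol\leq n^{n-1}\lct(\m_x)$ in Corollary~\ref{cor:lct}. This strengthens Han's inequality $\nvol\leq n^{n-1}\mld_x$ \cite{Han26}.

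At the top of the range of volumes, the method identifies the singular members of the bounded family.

\begin{introthm}\label{thm:gap}
Let $(X,\Delta;x)$ be a klt singularity of dimension $n\geq2$ with $X$ singular at $x$. Then $\nvol(X,\Delta;x)\leq 2(n-1)^n$. If equality holds, then $\Delta=0$ near $x$ and $x$ is an ordinary double point.
\end{introthm}

For $\Delta=0$ this is the gap conjecture of Spotti and Sun \cite{SS17}. It was proved in dimension three in \cite{LiuXu19} and in all dimensions in \cite{OAI26}. Theorem~\ref{thm:gap} is new only when $K_X$ is not $\QQ$-Cartier.

To prove these results, we pick a point $y\neq x$ at which all homogeneous functions of degree in $(0,\sigma)$ vanish, and a function $g\in R_\sigma$ with $g(y)=1$. Functions of degree less than $\sigma$ cannot tell $y$ from the vertex. By Nadel vanishing, this improves the K-semistability inequality at $y$. The improvement is exactly what is needed for the level set $\{g=1\}$, which has volume $\theta\sigma$, to be semistable at $y$ (Proposition~\ref{prop:level}). We then separate points on this level set.

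We use basis type divisors \cite{FO18,BJ20} and their local version \cite{XZ21}. From Abban and Zhuang \cite{AZ22} we take bases compatible with two filtrations, and refinement along a divisor. We also use the volume estimates of Fujita and Liu \cite{Fuj18,Liu18}, and isolated non-klt points as in \cite{AS95}. The closest precedent for the inequality $\theta\sigma\leq1$ is \cite[Proposition 3.3]{Han26}. For a quasi-regular cone, that result bounds the order of the stabilizer of $y$, but it does not produce a function which is nonzero at $y$.

\section{Preliminaries}

We work over $\CC$, and boundaries $\Delta$ are effective $\QQ$-divisors. We follow \cite{KM98} for singularities of pairs. The log discrepancy of a valuation $v$ is $\aXD(v)$. The normalized volume $\nvol(X,\Delta;x)$ is the infimum of $\aXD(v)^n\vol(v)$ over the valuations centered at $x$.

\subsection{K-semistable singularities}

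A \emph{log Fano cone} is an affine klt pair $(X=\Spec R,\Delta)$ with an effective action of a torus $\TT$ such that one point $x$, the vertex, lies in every orbit closure. A \emph{polarization} is a real cocharacter $\xi$ which is positive on all nonzero weights of $R$. It defines a grading $R=\bigoplus_{\lambda\ge0} R_\lambda$ with $R_0=\CC$, whose set of degrees is discrete. After replacing $\TT$ by the torus generated by $\xi$, the spaces $R_\lambda$ are the weight spaces.

For $0\neq s\in R$, let $\xi(s)$ and $\deg s$ be the smallest and the largest degree of a nonzero component of $s$. Then $\xi$ is a valuation centered at $x$. The cone is a \emph{K-semistable singularity} if some polarization $\xi$ computes $\nvol(X,\Delta;x)$; see \cite[Theorem 2.34]{LX18}.

Unless we say otherwise, $(X,\Delta;x)$ denotes a K-semistable singularity of dimension $n\geq2$, with $\aXD(\xi)=n$. Thus
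\begin{equation}\label{eq:growth}
\dim R_{\leq\lambda}=\theta\lambda^n/n!+o(\lambda^n).
\end{equation}
If $m(K_X+\Delta)$ is Cartier, then it has a homogeneous generator $\omega$. For every polarization $\xi'$, the $\xi'$-degree of $\omega$ is $m\,\aXD(\xi')$ \cite[Lemma 2.18]{LX18}.

By the graded Nakayama lemma, $\sigma$ is also the least number such that $x$ is the only common zero of the homogeneous functions of degree in $(0,\sigma]$.

The next result is needed only for Corollary~\ref{cor:lct} and Theorem~\ref{thm:gap}.

\begin{theorem}[\cite{XZ25}, see also {\cite[Section 2.3]{XZ24}}]\label{thm:sdt}
Every klt singularity has a special degeneration to a K-semistable singularity with the same normalized volume.
\end{theorem}

\subsection{Functions from isolated non-klt points}

By a \emph{principal divisor} we mean a finite sum $B=\sum c_i\dv(s_i)$ with real $c_i\geq0$ and $0\neq s_i\in R$. We set $\deg B=\sum c_i\deg s_i$.

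Let $U\subset R$ be a finite-dimensional subspace. A \emph{general divisor of weight $\gamma$ from $U$} is $H=\frac\gamma M\sum_{j=1}^M\dv(h_j)$, where $M>\gamma$ and the $h_j\in U$ are general. By Bertini's theorem, adding $H$ to a given pair does not change its non-klt locus outside the base locus of $U$.

\begin{lemma}\label{lem:nadel}
Let $\lambda\geq0$, and let $B$ be a principal divisor with $\deg B<n+\lambda$. Let $p$ be an isolated point of $\Nklt(X,\Delta+B)$. Then some $s\in R_{\leq\lambda}$ is nonzero at $p$ and vanishes on the rest of $\Nklt(X,\Delta+B)$.
\end{lemma}

\begin{proof}
Increase $\lambda$ slightly, so that it is not a degree of $R$ and $R_{\leq\lambda}$ is unchanged. Replacing $\xi$ by a nearby rational polarization then preserves both $R_{\leq\lambda}$ and the inequality $\deg B<\aXD(\xi)+\lambda$. After rescaling $\xi$ and $\lambda$, we may assume that $\xi$ is primitive and integral. Put $A=\aXD(\xi)$.

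Let $W=\Proj R[t]$ with $\deg t=1$, and let $V=\{t=0\}=W\setminus X$. Then $V$ is an ample $\QQ$-Cartier prime divisor, and $H^0(W,kV)=R_{\leq k}$. The closures of $B$ and $\Delta$ satisfy
\[
B_W\sim_{\mathbb R}(\deg B)V,\qquad K_W+\Delta_W\sim_\QQ-(A+1)V .
\]
The second relation is obtained from the divisor of $\omega$. Hence, for $k=\lfloor\lambda\rfloor$, the divisor $L=kV-(K_W+\Delta_W+B_W)$ is ample.

Take a log resolution $\pi\colon W'\to W$ and put $\cJ=\pi_*\CO_{W'}(K_{W'}+\lceil\pi^*L\rceil)$. This is a subsheaf of $\CO_W(kV)$ which restricts on $X$ to the multiplier ideal of $(X,\Delta+B)$. Kawamata--Viehweg vanishing gives $H^1(W,\cJ)=0$. The point $p$ is isolated in the support of $\CO_W(kV)/\cJ$. So the section of this quotient which is $1$ at $p$ and $0$ elsewhere lifts to $R_{\leq k}$.
\end{proof}

\subsection{Basis divisors}

Let $P$ be a finitely generated normal domain of dimension $e\geq1$. Suppose that $P$ is the increasing union of finite-dimensional subspaces $P_\lambda$, for $\lambda\geq0$, such that
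\[
1\in P_0,\qquad P_\lambda P_\mu\subset P_{\lambda+\mu},\qquad
\dim P_\lambda=V\lambda^e/e!+o(\lambda^e)
\]
for some $V>0$. We call $V$ the \emph{volume} of $P$.

A \emph{filtration} $F$ is a family of subspaces $F^aP_\lambda\subset P_\lambda$, decreasing in $a\geq0$, with $F^0P_\lambda=P_\lambda$ and $F^aP_\lambda\cdot F^bP_\mu\subset F^{a+b}P_{\lambda+\mu}$. We set
\[
\Sigma_F(\lambda)=\int_0^\infty\dim F^aP_\lambda\,da,\qquad
S_\lambda(F)=\frac{(e+1)\,\Sigma_F(\lambda)}{\lambda\dim P_\lambda}.
\]
A valuation $v$ with a center on $\Spec P$ gives the filtration $\{v\geq a\}$, which we also denote by $v$. The next lemma is a version of \cite[Corollary 2.10]{BJ20} for real degrees.

\begin{lemma}\label{lem:uniform}
The limit $S(F)=\lim_{\lambda\to\infty}S_\lambda(F)$ exists in $[0,\infty]$. There is a function $\kappa(\lambda)\to1$, independent of $F$, such that $S_\lambda(F)\leq\kappa(\lambda)S(F)$.
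\end{lemma}

\begin{proof}
Let $\nu$ be the $\ZZ^e$-valued valuation of a flag at a smooth point. It takes exactly $\dim U$ values on the nonzero elements of a finite-dimensional subspace $U\subset P$. By clearing denominators, we find $b>0$ and $u_0\in\ZZ^e$ such that $\nu$ takes all values in $u_0+\{0,1\}^e$ on $P_b$. Hence it takes all values in $ku_0+\{0,\dots,k-1\}^e$ on $P_{kb}$.

Multiplying these elements by $k$-th powers of elements of $F^aP_\lambda$, and counting values, we get
\[
\dim F^{ka}P_{k(\lambda+b)}\geq k^e\dim F^aP_\lambda .
\]
Thus $\Sigma_F(k(\lambda+b))\geq k^{e+1}\Sigma_F(\lambda)$. Since $\Sigma_F$ is nondecreasing,
\[
\liminf_{\mu\to\infty}\frac{\Sigma_F(\mu)}{\mu^{e+1}}\geq\frac{\Sigma_F(\lambda)}{(\lambda+b)^{e+1}}
\]
for every $\lambda$. Both claims follow.
\end{proof}

Let $v$ be a divisorial valuation centered at a closed point. The condition $v\geq a$ has codimension at most $\vol(v)a^e/e!+o(a^e)$ in $P_\lambda$. Integrating over $0\leq a\leq\lambda(V/\vol(v))^{1/e}$, as in \cite{Fuj18,Liu18}, gives
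\begin{equation}\label{eq:count}
S_\lambda(v)\geq e\,\big(V/\vol(v)\big)^{1/e}-o(1).
\end{equation}
For $v=\ord_p$ with $p$ a smooth point, the error term does not depend on $p$.

A \emph{basis divisor of level $\lambda$} is $B=\frac{e+1}{\lambda N}\sum_{i=1}^N\dv(s_i)$, where $s_1,\dots,s_N$ is a basis of $P_\lambda$. We have $v(B)\leq S_\lambda(v)$, with equality if the basis is compatible with the filtration $v$. Any two filtrations of a finite-dimensional vector space have a common compatible basis \cite[Lemma 3.1]{AZ22}.

\begin{definition}
A klt pair $(\Spec P,\Gamma)$ is \emph{semistable at} a closed point $p$ if $S(v)\leq a_{(\Spec P,\Gamma)}(v)$ for all divisorial valuations $v$ centered at $p$.
\end{definition}

\begin{lemma}\label{lem:open}
Suppose that $(\Spec P,\Gamma)$ is semistable at $p$, and let $0<c<1$. For every $\lambda\gg0$ there is an open neighborhood of $p$ on which $(\Spec P,\Gamma+cB)$ is klt for all basis divisors $B$ of level $\lambda$.
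\end{lemma}

\begin{proof}
Fix $c<c'<1$ and take $\lambda$ with $c'\kappa(\lambda)\leq1$. All divisors centered at $p$ have nonnegative log discrepancy for $\Gamma+c'B$. So this pair is lc at $p$, and $\Gamma+cB$ is klt at $p$.

It remains to choose the neighborhood independently of $B$. To a complete flag $U_1\subset\dots\subset U_N=P_\lambda$ attach the ideal $I=\prod_j(U_jP)$. For any valuation $v$, the maximum of $v(I)$ over all flags is $\Sigma_v(\lambda)$. This is also the maximum of $\sum v(s_i)$ over all bases. Hence the pairs $\Gamma+cB$ are all klt at a point if and only if the pairs $(\Spec P,\Gamma;I^{c(e+1)/(\lambda N)})$ are all klt there.

By lower semicontinuity of log canonical thresholds, the non-klt loci of the latter pairs form a closed subset of the product of $\Spec P$ with the flag variety. The flag variety is proper, so the image of this subset in $\Spec P$ is closed.
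\end{proof}

We apply these notions first to $R$ with the subspaces $R_{\leq\lambda}$. By \eqref{eq:growth}, the volume is $\theta$ and $S(\xi)=n$.

\begin{theorem}[{\cite[Theorem 3.10]{XZ21}}]\label{thm:xz}
A K-semistable singularity is semistable at its vertex.
\end{theorem}

In \cite{XZ21} the inequality $S(v)\leq\aXD(v)$ is proved for the filtration which $v$ induces on the quotients $R/\{\xi\geq\lambda\}$. That filtration contains the image of ours, and the normalizations agree, so our statement follows.

Let $h\in R_b$ be nonzero, with $b>0$. A basis divisor compatible with the powers of $(h)$ contains $(1/b+o(1))\dv(h)$. Theorem~\ref{thm:xz} and Lemma~\ref{lem:open} therefore give the Lichnerowicz inequality $b\geq1$. In particular $\sigma\geq1$.

\section{Semistability of level sets}

Put $d=n-1$. By the minimality of $\sigma$, we can choose $g\in R_\sigma$ such that the set
\[
Z=\{y\in X\mid g(y)=1\text{ and }s(y)=0\text{ for all }s\in R_\lambda,\ 0<\lambda<\sigma\}
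\]
is nonempty. Let $Y=\dv(g-1)$ and $P=R/(g-1)$. Let $P_\lambda$ be the image of $R_{\leq\lambda}$ in $P$, and put $\Delta_Y=\Delta|_Y$.

\begin{lemma}\label{lem:Y}
The scheme $Y$ is a normal variety, the pair $(Y,\Delta_Y)$ is klt, and $P$ has volume $\theta\sigma$.
\end{lemma}

\begin{proof}
Choose a subgroup $\CC^*\subset\TT$, with coordinate $\tau$, for which $g$ has weight $k>0$. The action map
\begin{equation}\label{eq:cover}
Y\times\CC^*\longrightarrow X\setminus\{g=0\}
\end{equation}
is an \'etale $\mu_k$-cover. It pulls $g$ back to $\tau^k$ and $\Delta$ back to $\Delta_Y\times\CC^*$. So $Y$ is normal and $(Y,\Delta_Y)$ is klt.

The group $\mu_k$ permutes the $l$ components of $Y$ transitively. Thus there is a locally constant function $\chi\colon Y\to\mu_l$ such that $\chi\tau^{k/l}$ descends to a function $h$ with $h^l=g$. Since $R$ is a normal graded domain, $h\in R_{\sigma/l}$. As $h$ does not vanish on $Z$, we get $l=1$.

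Finally, there are exact sequences
\begin{equation}\label{eq:exact}
0\longrightarrow R_{\leq\lambda-\sigma}\xrightarrow{\ g-1\ }R_{\leq\lambda}\longrightarrow P_\lambda\longrightarrow0 .
\end{equation}
Hence $\sum_{j\geq0}\dim P_{\lambda-j\sigma}=\dim R_{\leq\lambda}$. Since $\dim P_\lambda$ is nondecreasing, \eqref{eq:growth} yields $\dim P_\lambda=\theta\sigma\lambda^d/d!+o(\lambda^d)$.
\end{proof}

The following lemma is the improved K-semistability inequality mentioned in the introduction.

\begin{lemma}\label{lem:improved}
Let $w$ be a divisorial valuation on $X$ centered at a point $y\in Z$. Then
\[
S(w)+\Big(1-\frac1\sigma\Big)w(g-1)\leq\aXD(w).
\]
\end{lemma}

\begin{proof}
Fix $0<c<1$. Let $B_\lambda$ be a basis divisor of $R_{\leq\lambda}$ compatible with both $\xi$ and $w$. Then $\deg B_\lambda\leq n+1$ and $\xi(B_\lambda)\to n$. Put
\[
B=cB_\lambda+c\Big(1-\frac1\sigma\Big)Y .
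\]
We have $\deg B\leq c(n+\sigma)$ and $\xi(B)\to cn$. Take $\lambda\gg0$. Then $\deg B-\xi(B)<\sigma$ and $\xi(B)<n$. Since $x\notin Y$, the pair $(X,\Delta+B)$ is klt at $x$ by Theorem~\ref{thm:xz} and Lemma~\ref{lem:open}.

Let $x_i$ be homogeneous generators of $\m_x$, of degrees $d_i$. For $q\gg0$, let $U$ be the span of the functions $x_i^{\lceil q/d_i\rceil}$. Its base locus is $\{x\}$, and its nonzero elements satisfy $q\leq\xi(h)\leq\deg h\leq q+\max d_i$. Let $H$ be a general divisor of weight $(n-\xi(B))/q$ from $U$. Then
\[
\xi(B+H)\geq n=\aXD(\xi),\qquad \deg(B+H)<n+\sigma .
\]
So $\Nklt(X,\Delta+B+H)$ is the disjoint union of $\{x\}$ and $\Nklt(X,\Delta+B)$.

Lemma~\ref{lem:nadel} gives a function $s$ with $\deg s<\sigma$ and $s(x)\neq0$ which vanishes on $\Nklt(X,\Delta+B)$. Since $y\in Z$, we have $s(y)=s(x)\neq0$. Therefore $(X,\Delta+B)$ is klt at $y$, and $w(B)<\aXD(w)$. Now let $\lambda\to\infty$, and then $c\to1$.
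\end{proof}

\begin{proposition}\label{prop:level}
The pair $(Y,\Delta_Y)$ is semistable at every point of $Z$.
\end{proposition}

\begin{proof}
Let $v=\ord_E$ be a divisorial valuation on $Y$ centered at $y\in Z$, with log discrepancy $A$. For an integer $t>0$, extend $v$ to $Y\times\CC^*$ by
\[
v_t\Big(\sum_j f_j(\tau-1)^j\Big)=\min_j\big(v(f_j)+tj\big),\qquad f_j\in P .
\]
Through the \'etale map \eqref{eq:cover}, this is a divisorial valuation on $X$ centered at $y$. It satisfies $\aXD(v_t)=A+t$ and $v_t(g-1)=t$. Moreover,
\begin{equation}\label{eq:restrict}
v_t(s)\geq\min\{v(s|_Y),t\}\qquad\text{for all }s\in R .
\end{equation}

Let $F_t^aP_\lambda$ be the image of $\{s\in R_{\leq\lambda}\mid v_t(s)\geq a\}$. This defines a filtration $F_t$ on $P$. By \eqref{eq:exact},
\[
\Sigma_{v_t}(\lambda)=\Sigma_{v_t}(\lambda-\sigma)+t\dim R_{\leq\lambda-\sigma}+\Sigma_{F_t}(\lambda).
\]
We sum this identity over $\lambda,\lambda-\sigma,\lambda-2\sigma,\dots$ and divide by $\theta\lambda^{n+1}/(n+1)!$. By Lemma~\ref{lem:Y}, $\Sigma_{F_t}(\lambda)/\lambda^n$ tends to $S(F_t)\theta\sigma/n!$. In the limit we obtain
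\[
S(v_t)=\frac t\sigma+S(F_t).
\]
Lemma~\ref{lem:improved} for $w=v_t$ now reads $t+S(F_t)\leq A+t$. Hence $S(F_t)\leq A$ for every $t$.

Fix $\lambda$, and take $t$ larger than all values of $v$ on $P_\lambda\setminus\{0\}$. By \eqref{eq:restrict} and Lemma~\ref{lem:uniform},
\[
S_\lambda(v)\leq S_\lambda(F_t)\leq\kappa(\lambda)S(F_t)\leq\kappa(\lambda)A .
\]
Since $\kappa$ does not depend on $t$, letting $\lambda\to\infty$ gives $S(v)\leq A$.
\end{proof}

\begin{corollary}\label{cor:sigma}
We have $\theta\sigma\leq1$.
\end{corollary}

\begin{proof}
Fix $0<c<1$ and take $\lambda\gg0$. By Proposition~\ref{prop:level} and Lemma~\ref{lem:open}, there is a smooth point $p\in Y$ at which $(Y,\Delta_Y+cB)$ is klt for all basis divisors $B$ of level $\lambda$. Thus $cS_\lambda(\ord_p)<d$. By \eqref{eq:count}, it follows that $c(\theta\sigma)^{1/d}\leq1$. Let $c\to1$.
\end{proof}

\section{The Noether bound for K-semistable singularities}

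We keep the notation of the previous section. A basis divisor can be made very singular at two points at once. The next lemma turns such a divisor into a function.

\begin{lemma}\label{lem:separate}
Let $y_1\neq y_2$ be smooth points of $Y$ which are not separated by $R_{\leq\sigma}$. Let $0<c<1$ and $\gamma>0$. Suppose that $B_Y$ is a basis divisor on $Y$ such that
\begin{enumerate}
\item the pair $(Y,\Delta_Y+cB_Y)$ is klt at $y_1$, and
\item $\ord_{y_i}(cB_Y)>d-\gamma$ for $i=1,2$.
\end{enumerate}
Then $R_{\leq\sigma(1+\gamma)}$ separates $y_1$ and $y_2$.
\end{lemma}

\begin{proof}
Lifting the basis from $P_\lambda$ to $R_{\leq\lambda}$ gives a principal divisor $B$ with $B|_Y=cB_Y$ and $\deg B\leq cn$. Let $H$ be a general divisor of weight $\gamma$ from
\[
U=\{h\in R_{\leq\sigma}\mid h(y_1)=0\}.
\]
The base locus of $U$ is a fiber of the finite map $X\to\Spec\CC[R_{\leq\sigma}]$. So it is finite, and it contains $y_1$ and $y_2$.

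The divisor $(B+H)|_Y$ has multiplicity greater than $d=\dim Y$ at both points. By adjunction, $(X,\Delta+Y+B+H)$ is not lc at either of them. For small $\eta>0$, the same holds for $(X,\Delta+B')$, where
\[
B'=(1-\eta)Y+B+H .
\]
On the other hand, $(X,\Delta+Y+B)$ is plt near $y_1$ by inversion of adjunction \cite[Theorem 5.50]{KM98}. So $(X,\Delta+(1-\eta)Y+B)$ is klt near $y_1$. Hence $y_1$ is an isolated point of $\Nklt(X,\Delta+B')$, and $y_2$ is another point of this locus. Since $\deg B'<n+\sigma(1+\gamma)$, Lemma~\ref{lem:nadel} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noether}]
We have already shown that $1\leq\sigma\leq1/\theta$. Put $\delta=d(1-(\theta\sigma)^{1/d})\geq0$, so that $\beta=\sigma(1+\delta)$. The two upper bounds for $\beta$ follow from $\log u\leq u-1$.

The map $\varphi\colon X\to\Spec\CC[R_{\leq\beta}]$ is finite and $\TT$-equivariant. Suppose that it has degree at least two. We have $Y=\varphi^{-1}(\varphi(Y))$, and the translates of $Y$ cover $X\setminus\{g=0\}$. So the general fiber of $Y\to\varphi(Y)$ also has at least two points.

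Choose $\gamma>\delta$ with $R_{\leq\sigma(1+\gamma)}=R_{\leq\beta}$. Choose $0<c<1$ with $c(d-\delta)>d-\gamma$. By \eqref{eq:count}, for $\lambda\gg0$ we have
\[
cS_\lambda(\ord_p)>d-\gamma\qquad\text{for every smooth point }p\in Y.
\]
By Proposition~\ref{prop:level} and Lemma~\ref{lem:open}, there is a dense smooth open subset $Y^\circ\subset Y$ on which $(Y,\Delta_Y+cB_Y)$ is klt for all basis divisors $B_Y$ of level $\lambda$.

Pick distinct points $y_1,y_2\in Y^\circ$ with $\varphi(y_1)=\varphi(y_2)$. Let $B_Y$ be compatible with both $\ord_{y_1}$ and $\ord_{y_2}$. By Lemma~\ref{lem:separate}, the space $R_{\leq\beta}$ separates $y_1$ and $y_2$, which is a contradiction. Thus $\varphi$ is finite and birational, and $X$ is the normalization of its image.
\end{proof}

\begin{example}\label{ex:sharp}
Let $\mu_r$ act on $\bA^n$ by scalars. The quotient has $\theta=1/r$, and it has no nonconstant function of degree less than $r$.

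For a rational number $\theta\in(0,1]$, the pair $(\bA^n,(1-\theta)\{x_1=0\})$ is K-semistable of density $\theta$. Its coordinates have degrees $(1/\theta,1,\dots,1)$. In both examples $\sigma=1/\theta$, so Theorem~\ref{thm:noether} fails for any smaller degree.

The refined bound can also be attained when $\theta\sigma<1$. The surface singularity $D_4$ has $\theta=1/8$ and generators of degrees $4,4,6$. Here $\sigma=4$ and $\beta=6$.
\end{example}

\begin{corollary}\label{cor:hyper}
If $X$ is a hypersurface, then $R=\CC[R_{\leq1/\theta}]$.
\end{corollary}

\begin{proof}
Let $x_0,\dots,x_n$ be homogeneous generators of $R$. Those of degree at most $1/\theta$ generate $\CC[R_{\leq1/\theta}]$. If one of them is missing, this $n$-dimensional algebra has at most $n$ generators, so it is a polynomial ring. It is then normal, and equals $R$ by Theorem~\ref{thm:noether}.
\end{proof}

\section{Effective boundedness for K-semistable singularities}

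Let $\fa$ be the $\m_x$-primary ideal generated by the homogeneous functions of degree in $(0,\sigma]$. Since $R$ is finite over $\CC[R_{\leq\sigma}]$, there is a constant $C$ such that
\begin{equation}\label{eq:powers}
R_\lambda\subset\fa^k\qquad\text{whenever }\lambda\geq k\sigma+C .
\end{equation}
Let $v$ be a divisorial valuation centered at $x$. Applying \eqref{eq:powers} to powers of homogeneous elements gives the first inequality below. The second follows from the first, Theorem~\ref{thm:xz}, and $S(\xi)=n$:
\begin{equation}\label{eq:compare}
v(s)\geq\frac{v(\fa)}\sigma\,\xi(s)\quad\text{for }0\neq s\in R,\qquad
\aXD(v)\geq S(v)\geq\frac{v(\fa)}\sigma\,n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $s$ be homogeneous of degree greater than $n(\sigma-1)$. By \eqref{eq:compare},
\[
v(s)+\aXD(v)>n\,v(\fa)
\]
for all divisorial valuations centered at $x$. For the other divisorial valuations with a center on $X$, this holds because $v(\fa)=0$. So $s$ lies in the multiplier ideal $\cJ((X,\Delta);\fa^n)$. By Skoda's theorem \cite[Section 9.6]{Laz04}, this ideal is contained in $\fa$. If also $\deg s>\sigma$, then $s\in\m_x\fa$. Therefore $R$ is generated in degrees at most $D=\max\{\sigma,n(\sigma-1)\}$. The first claim follows from $\sigma\leq1/\theta$.

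Polynomials of ordinary degree at most $k$ on $\bA^N$ restrict to elements of $R_{\leq kD}$. By \eqref{eq:growth}, $\deg\overline X\leq\theta D^n\leq n^n\theta^{1-n}$. The variety $\overline X$ lies in no hyperplane, so $N-n<\deg\overline X$.

Choose algebraically independent homogeneous functions $x_1,\dots,x_n$ of degree at most $\sigma$. Let $\omega$ be a homogeneous generator of $m(K_X+\Delta)$, and write
\[
(dx_1\wedge\dots\wedge dx_n)^{\otimes m}=J\omega .
\]
Then $J\in R$ is nonzero and homogeneous of degree at most $mn(\sigma-1)$, and $\dv(J)\geq m\Delta$. All generators have degree at least $1$. So $J$ is the restriction of a polynomial of ordinary degree at most $mn(\sigma-1)$. By B\'ezout's theorem,
\[
\deg\overline\Delta\leq n(\sigma-1)\deg\overline X\leq n^{n+1}\theta^{-n}.
\]
If $\nvol>\epsilon$ and the nonzero coefficients exceed $\eta$, then $N$, $\deg\overline X$ and the degree of the support of $\overline\Delta$ are bounded. Log boundedness follows from the existence of Chow varieties.
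\end{proof}

\begin{corollary}\label{cor:lct}
Every klt singularity $(X,\Delta;x)$ of dimension $n\geq2$ satisfies
\[
\nvol(X,\Delta;x)\leq n^{n-1}\lct(X,\Delta;\m_x).
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:sdt} and lower semicontinuity of log canonical thresholds, we may assume that the singularity is K-semistable. Then \eqref{eq:compare} and Corollary~\ref{cor:sigma} give $\lct(\m_x)\geq\lct(\fa)\geq n/\sigma\geq n\theta$.
\end{proof}

\section{Singularities of large normalized volume}

Put $\theta_n=2(1-1/n)^n$. This sequence is strictly increasing. When $X$ is singular, we look for a function of small degree on $Y$ which vanishes to order two at a point of $Z$.

\begin{lemma}\label{lem:tangent}
Suppose that $X$ is singular at $x$ and that $Y$ is smooth along $Z$. Then there are $y\in Z$, $\rho\geq1$ and $0\neq\ell\in P_{\rho\sigma}$ such that
\[
\ord_y(\ell)\geq2\qquad\text{and}\qquad S(\ord_y)\leq n-\rho .
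\]
Here $\ord_y$ and $S$ are taken on $Y$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:level}, $S(\ord_y)\leq n-1$ for all $y\in Z$. If the lemma fails with $\rho=1$, then $P_\sigma\to\CO_{Y,y}/\m_y^2$ is injective for all $y\in Z$. In that case $\dim R_{\leq\sigma}-1=\dim P_\sigma\leq n$.

Since $R$ is finite over $\CC[R_{\leq\sigma}]$, equality holds, and $R_{\leq\sigma}$ defines a finite map $X\to\bA^n$. This map is flat because $X$ is Cohen--Macaulay. It has degree at least two because $X$ is singular. Its restriction $Y\to\bA^{n-1}$ is \'etale along $Z$, and $Z$ is a union of fibers. Hence $Z$ contains two points $y_1\neq y_2$ which are not separated by $R_{\leq\sigma}$.

Assume $S(\ord_{y_1})\leq S(\ord_{y_2})$, and put $\rho=n-S(\ord_{y_1})\geq1$. Let $\gamma>\rho-1$. For $c$ close to $1$, a basis divisor of high level compatible with both points satisfies the hypotheses of Lemma~\ref{lem:separate}. Letting $\gamma\to\rho-1$, we find that $R_{\leq\rho\sigma}$ separates $y_1$ and $y_2$. So $\dim P_{\rho\sigma}\geq n+1$, and some nonzero $\ell\in P_{\rho\sigma}$ lies in $\m_{y_1}^2$.
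\end{proof}

\begin{lemma}\label{lem:amgm}
In the situation of Lemma~\ref{lem:tangent}, we have $\theta\leq\theta_n$. If equality holds, then $\sigma=n/(n-1)$.
\end{lemma}

\begin{proof}
Let $k=\ord_y(\ell)\geq2$. Choose local coordinates $z_1,\dots,z_d$ at $y$ such that $z_1^k$ occurs in $\ell$. Order monomials by total degree, and break ties lexicographically so that $z_1^k$ is the least monomial of degree $k$. Let $\Gamma_\lambda\subset\ZZ^d_{\geq0}$ be the set of exponents of the least monomials of the nonzero elements of $P_\lambda$. Then $|\Gamma_\lambda|=\dim P_\lambda$. Along a suitable sequence $\lambda\to\infty$, the limits
\[
m_i=\lim\frac n{\lambda|\Gamma_\lambda|}\sum_{\alpha\in\Gamma_\lambda}\alpha_i
\]
exist, and $\sum m_i=S(\ord_y)\leq n-\rho$.

Since $\ell^jP_{\lambda-j\rho\sigma}\subset P_\lambda$, at least $\dim P_{\lambda-j\rho\sigma}$ elements of $\Gamma_\lambda$ have $\alpha_1\geq2j$. Summing over $j\geq1$ gives $m_1\geq2/(\rho\sigma)$.

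For weights $b_i>0$, the number of $\alpha\in\ZZ_{\geq0}^d$ with $\sum b_i\alpha_i<a$ is asymptotic to $a^d/(d!\prod b_i)$. As in \eqref{eq:count}, we get $\sum b_im_i\geq d(\theta\sigma\prod b_i)^{1/d}$. This forces $m_i>0$, and the choice $b_i=1/m_i$ gives $\theta\sigma\leq\prod m_i$.

Now apply the inequality of arithmetic and geometric means to the $n$ numbers $m_1/2,m_1/2,m_2,\dots,m_d$. We obtain
\[
\theta\leq\frac1\sigma\prod_i m_i\leq2\rho\Big(\frac{m_1}2\Big)^2m_2\cdots m_d
\leq2\rho\Big(\frac{n-\rho}n\Big)^n\leq\theta_n .
\]
The last step uses that $\rho(n-\rho)^n$ is strictly decreasing on $[1,n]$. Equality throughout forces $\rho=1$ and $1/\sigma=m_1/2=(n-1)/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We use induction on $n$. A singular point can only degenerate to a singular point. An ordinary double point deforms only to smooth points and ordinary double points. A boundary through $x$ degenerates to a nonzero boundary. By Theorem~\ref{thm:sdt}, we may therefore assume that $(X,\Delta;x)$ is K-semistable.

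The normalized volume is an infimum over divisorial valuations \cite[Theorem 1.3]{LX20}. So Proposition~\ref{prop:level} and \eqref{eq:count} give
\[
\theta\leq\theta\sigma\leq\theta(Y,\Delta_Y;y)\qquad\text{for all }y\in Z .
\]
If $Y$ is singular at some $y\in Z$, then $n\geq3$, and induction gives $\theta\leq\theta_{n-1}<\theta_n$. Otherwise, Lemma~\ref{lem:amgm} gives $\theta\leq\theta_n$.

Suppose that $\theta=\theta_n$. Then $\sigma=n/(n-1)$ and $\theta\sigma^n=2$. Let $h\neq0$ be homogeneous of degree $b>0$. As in Lemma~\ref{lem:Y}, we have $\dim(R/h)_{\leq\lambda}=\theta b\lambda^d/d!+o(\lambda^d)$. By \eqref{eq:powers}, the multiplicities at $x$ satisfy
\[
2\leq e(R)\leq e(R/h)\leq\theta b\sigma^{n-1}=2b/\sigma .
\]
So all positive degrees are at least $\sigma$. It follows that $R_\sigma$ contains a system of parameters $x_1,\dots,x_n$. The ring $R$ is free of rank $\theta\sigma^n=2$ over $\CC[x_1,\dots,x_n]$. Thus $X=\{f^2=q(x_1,\dots,x_n)\}$ for a homogeneous generator $f$.

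The form $dx_1\wedge\dots\wedge dx_n/f$ generates $K_X$. Hence
\[
n=\aXD(\xi)=n\sigma-\deg f-\xi(\Delta),
\]
that is, $\deg f+\xi(\Delta)=\sigma$. Since $\deg f\geq\sigma$, we get $\Delta=0$ and $\deg f=\sigma$. So $X$ is a quadric cone.

If $X$ were singular at a point $y\neq x$, we could choose $g\in R_\sigma$ with $g(y)=1$. Then $y\in Z$ would be a singular point of $Y$, and $\theta<\theta_n$ as above. Hence the quadric is nondegenerate, and $x$ is an ordinary double point.
\end{proof}

\end{document}
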